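\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,geometry,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\OD}{\mathcal{O}_D}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\KK}{\mathrm{K}}
\newcommand{\rT}{\mathrm{T}}
\newcommand{\Knp}{\KK(n{+}1)}
\newcommand{\Tnp}{\rT(n{+}1)}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BPn}{\mathrm{BP}\langle n\rangle}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TR}{\mathrm{TR}}
\newcommand{\can}{\mathrm{can}}
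\newcommand{\too}{\longrightarrow}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\eq}{eq}
\DeclareMathOperator*{\colim}{colim}

\title{Cyclotomic Completion Does Not Repair the Telescope Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that at every prime and every height $h\geq 3$ there are cyclotomically complete $\rT(h)$-local spectra that are not $\KK(h)$-local.
This follows from a classification: for a closed subgroup $H$ of the Morava stabilizer group, $\KK(E_n^{hH})$ satisfies the telescope conjecture at height $n{+}1$ exactly when $H$ is finite.
The main input is a Quillen--Lichtenbaum estimate, uniform in an automorphism of $E_n$, which we derive from the redshift bound.
\end{abstract}

\section*{Introduction}

Ravenel's telescope conjecture \cite{Rav} predicted that every $\rT(h)$-local spectrum is $\KK(h)$-local.
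Its disproof went through an intermediate category.
Carmeli--Schlank--Yanovski constructed the infinite cyclotomic extension $\Sph_{\rT(h)}[\omega_{p^\infty}]$ of the $\rT(h)$-local sphere \cite{CSY}, and a $\rT(h)$-local spectrum is called \emph{cyclotomically complete} if it is local with respect to this extension.
Barthel--Carmeli--Schlank--Yanovski \cite[\S7.3]{BCSY} showed that these spectra form a smashing localization $\widehat{\Sp}_{\rT(h)}$ of $\Sp_{\rT(h)}$, and asked whether the inclusions
\[
	\Sp_{\KK(h)} \subseteq \widehat{\Sp}_{\rT(h)} \subseteq \Sp_{\rT(h)}
\]
are strict.
Ben-Moshe--Carmeli--Schlank--Yanovski related the question to algebraic K-theory.

\begin{thm}[{\cite[Theorem B]{BMCSY}}]\label{cyc-redshift}
For every $\rT(n)$-local ring spectrum $R$ there is an isomorphism
\[
	L_{\Tnp}\KK(R[\omega_{p^\infty}]) \simeq (L_{\Tnp}\KK(R))[\omega_{p^\infty}],
\]
where the cyclotomic extensions are of heights $n$ and $n{+}1$ respectively.
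\end{thm}

Burklund--Hahn--Levy--Schlank \cite{BHLS} used this to prove that the second inclusion is strict for $h\geq 2$.
Their counterexamples are the K-theories of the fixed points of Adams operations on $\BPn$, and they are recognized by their failure to be cyclotomically complete.
This left open the possibility that the first inclusion is an equality, so that adjoining roots of unity would restore the conjecture.
We show that it does not.

\begin{theorem}[{Theorem \ref{main-cyc}}]\label{intro-cyc}
For every prime $p$ and every $h\geq 3$ we have
\[
	\Sp_{\KK(h)} \neq \widehat{\Sp}_{\rT(h)}.
\]
In fact, $\Sph_{\rT(h)}[\omega_{p^\infty}]$ is not $\KK(h)$-local.
\end{theorem}

Let $E_n$ be the Lubin--Tate spectrum of height $n$ over $\overline{\mathbb{F}}_p$, and let $\OD^\times$ be the Morava stabilizer group.
A closed subgroup $H\subseteq\OD^\times$ determines a ring of continuous fixed points $E_n^{hH}$ \cite{DH}.
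We deduce Theorem \ref{intro-cyc} from the following result, by taking $H$ to be the kernel of the cyclotomic character.

\begin{theorem}[{Theorem \ref{main-class}}]\label{intro-class}
Let $n\geq 1$ and let $H\subseteq\OD^\times$ be a closed subgroup.
Then $L_{\Tnp}\KK(E_n^{hH})$ is $\Knp$-local if and only if $H$ is finite.
\end{theorem}

The new part is the case of infinite $H$.
The finite case is a short consequence of Angelini-Knoll's theorem that $\KK(\BPn)$ satisfies the telescope conjecture \cite{AK}, together with Ben-Moshe's vanishing descent principle \cite{BM}.

\begin{remark}
For $n=1$ the kernel of the cyclotomic character is finite, so our method does not decide the case $h=2$ of Theorem \ref{intro-cyc}.
\end{remark}

The overall strategy is that of \cite{BHLS}: one studies descent for a $\ZZ$-action, and uses a Quillen--Lichtenbaum estimate to compare the action with the trivial one.
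Two of their inputs are unavailable for the automorphisms that we need.
Their $\Knp$-local descent comes from the cyclotomic tower, on which our automorphisms act trivially.
Their comparison with the trivial action requires a connective model of finite type, and $\tau_{\geq0}E_n$ is not of finite type for $n\geq2$.

Our estimate follows the pattern of Hahn--Wilson \cite{HW}, who bound $\TR$ by combining a Segal conjecture with the vanishing of the canonical map.
Ben-Moshe \cite{BM} recently deduced the redshift bound of Clausen--Mathew--Naumann--Noel \cite{CMNN} from their theorem.
We argue in the opposite direction.
We first prove the estimate modulo a finite complex of very large type, and then use the redshift bound to lower the type to $n{+}2$.

For an element $g\neq1$ of the stabilizer group that is close to the identity, the argument runs as follows.

\begin{enumerate}[label=(\arabic*)]
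\item Descent along $E_n^{hg}\to E_n$ holds for $\Knp$-local K-theory. Indeed, it can be checked after tensoring the rings with $\MU$, which makes the action free (Propositions \ref{formal} and \ref{descent}).
\item The spectrum $\TR$ of $\tau_{\geq0}E_n$, twisted by a power of $g$, is bounded above modulo a type $n{+}2$ complex, and the bound does not depend on the power (Proposition \ref{QL}).
\item If $\KK(E_n^{hg})$ satisfies the telescope conjecture, then by (1) certain Euler classes are $v_{n+1}$-power torsion. By (2), a single power of $v_{n+1}$ kills all of them (Proposition \ref{euler}).
\item Letting the twist tend to the identity, we find that $v_{n+1}$ is nilpotent in the topological periodic homology of $\tau_{\geq0}E_n$ (Proposition \ref{limit}). This contradicts Yuan's redshift theorem \cite{Yuan}.
\end{enumerate}

We do not use the results of \cite{BHLS}, so this also gives another proof that the telescope conjecture fails at all heights $h\geq2$.

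\section*{The Proof}

\begin{notn}
Fix a prime $p$ and $n\geq1$.
We write $k=\overline{\mathbb{F}}_p$, $E=E_n$ and $e=\tau_{\geq0}E$, so that
\[
	\pi_*e=W(k)[[u_1,\dots,u_{n-1}]][u], \qquad |u|=2.
\]
Let $\mm\subset\pi_0e$ be the maximal ideal, and let $A=e/(p,u)=k[[u_1,\dots,u_{n-1}]]$.

Fix $g\in1+p^2\OD$ with $g\neq1$.
Every positive power $\gamma$ of $g$ generates a closed subgroup isomorphic to $\ZZ_p$.
We write $(-)^{h\gamma}$ for the homotopy fixed points of the $\ZZ$-action generated by $\gamma$, and $R(\gamma)=\tau_{\geq0}(E^{h\gamma})$.

Let $F$ be the endomorphism ring of a $p$-local finite complex of type $n{+}1$, and let $v\in\pi_*F$ be a $v_{n+1}$-self map \cite{HS}.
\end{notn}

For a spectrum $X$, the localization $L_{\Tnp}X$ is $\Knp$-local if and only if
\begin{equation}\label{criterion}
	X\otimes\fib(v^{-1}F\to L_{n+1}F)=0.
\end{equation}
In particular, this property passes from a ring spectrum to its modules.

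We use the purity theorem \cite{LMMT,CMNN} in the following form.
For $m\geq2$, the functor $L_{\rT(m)}\KK$ inverts the $\rT(m{-}1)\oplus\rT(m)$-equivalences of ring spectra, and on connective ring spectra it agrees with $L_{\rT(m)}\TC$.
Thus
\[
	L_{\Tnp}\KK(E^{h\gamma})\simeq L_{\Tnp}\TC(R(\gamma)),
	\qquad
	L_{\Tnp}\KK(E)\simeq L_{\Tnp}\TC(e),
\]
and we have the redshift bound
\begin{equation}\label{bound}
	L_{\rT(m)}\TC(R(g))=0 \quad\text{for all $m\geq n{+}2$}.
\end{equation}
All group actions are Borel, and $\TT$ is the circle group.
Cyclotomic spectra are those of \cite{NS}, with a Frobenius only at $p$.

We start with descent.
The first statement allows us to tensor our rings with $\MU$.

\begin{prop}\label{formal}
Let $X$ be a bounded below cyclotomic spectrum.
If $\TC(X\otimes\THH(\MU^{\otimes s}))$ is $\Knp$-acyclic for $s=1,2$, then so is $\TC(X)$.
\end{prop}

\begin{proof}
Let $i\colon I\to\Sph$ be the fiber of $\Sph\to\THH(\MU)$, and let $Z$ be $\MU$ with the trivial cyclotomic structure.
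We claim that the composite $I\otimes I\to\Sph\to Z$ is null as a cyclotomic map.
There is a fiber sequence, natural in the cyclotomic spectrum $Y$,
\[
	\Omega\map_\TT(Y,Z^{tC_p})\xrightarrow{\ \partial\ }\map_{\mathrm{Cyc}}(Y,Z)\too\map_\TT(Y,Z).
\]
Since $\MU$ is commutative, the unit of $Z$ factors $\TT$-equivariantly through $\THH(\MU)$.
So $\iota\colon I\to\Sph\to Z$ is equivariantly null, and $\iota=\partial\beta$ for some $\beta$.
The composite in question is then $\partial(\beta\circ(1\otimes i))$.
Now $\beta\circ(1\otimes i)$ is the product of $\beta$ and $\iota$ for the equivariant $Z$-module structure on $Z^{tC_p}$, so it is null.
This proves the claim.

Let $Q$ be the cofiber of $I\otimes I\to\Sph$.
By the claim, the unit of the cyclotomic ring $Z$ extends over $Q$, so $Z$ is a retract of $Z\otimes Q$.
Modulo $p$, the functor $\TC$ is exact and lowers connectivity by at most one, and $\MU$ has finite skeleta.
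Hence $\TC(Z\otimes Y)/p\simeq\MU\otimes\TC(Y)/p$ for bounded below $Y$.
It follows that $\MU\otimes\TC(X)/p$ is a retract of $\MU\otimes\TC(X\otimes Q)/p$.

Finally, $Q$ is an extension of $\THH(\MU)$ by $I\otimes\THH(\MU)$, and the latter is the fiber of a map $\THH(\MU)\to\THH(\MU^{\otimes2})$.
So $\TC(X\otimes Q)$ is $\Knp$-acyclic, and we conclude since $\Knp_*\MU\neq0$.
\end{proof}

\begin{prop}\label{descent}
For every positive power $\gamma$ of $g$, the map $\TC(R(\gamma))\to\TC(e)^{h\gamma}$ is a $\Knp$-equivalence.
\end{prop}

\begin{proof}
Apply Proposition \ref{formal} to the fiber of $\THH(R(\gamma))\to\THH(e)^{h\gamma}$.
Since $(-)^{h\gamma}$ is a finite limit, it suffices to show that for $s\geq1$ the map
\begin{equation}\label{MU-coassembly}
	\TC(R(\gamma)\otimes\MU^{\otimes s})\too\TC(e\otimes\MU^{\otimes s})^{h\gamma}
\end{equation}
is a $\Tnp$-equivalence.
Put $B=L_{\KK(n)}(E\otimes\MU^{\otimes s})$, so that $B_*=E_*(\MU^{\otimes s})^\wedge_\mm$, and put
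\[
	b_l=\tau_{\geq0}(B^{h\gamma^{p^l}}), \qquad b_\infty=\colim_l b_l.
\]

We first show that $b_0\to b_l$ is a finite \'etale $\ZZ/p^l$-Galois extension.
A geometric point of $E_0(\MU)/\mm$ is a coordinate, up to rescaling, on the formal group of $E/\mm$.
No nontrivial strict automorphism fixes such a point.
So the group $\ZZ_p$ generated by $\gamma$ acts continuously on the discrete ring $B_0/\mm^j$, and freely on its geometric points.
This ring is therefore a pro-Galois extension of its invariants.
By Galois descent, $\gamma^{p^l}-1$ is surjective on every discrete semilinear module over it.

Passing to the limit over $j$, we see that $\gamma^{p^l}-1$ is surjective on $B_*$, so $\pi_*b_l$ consists of the invariants in $B_{\geq0}$.
We also see that $\pi_0b_l$ surjects onto the invariants in $B_0/\mm$, with kernel contained in the Jacobson radical.
Hence for every nontrivial $\sigma\in\ZZ/p^l$, the elements $\sigma x-x$ generate the unit ideal of $\pi_0b_l$.
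This says that $\pi_0b_0\to\pi_0b_l$ is Galois, and Galois descent then gives $\pi_*b_l\simeq\pi_0b_l\otimes_{\pi_0b_0}\pi_*b_0$, as required.

The map $b_0\to b_\infty^{h\gamma}$ is an isomorphism modulo $p$.
Indeed, after the faithfully flat base change to $b_\infty$, this reduces to the fact that the difference operator on locally constant functions $\ZZ_p\to\Fp$ is surjective with kernel $\Fp$.
By \'etale base change \cite{Mat} we have $\THH(b_\infty)\simeq b_\infty\otimes_{b_0}\THH(b_0)$.
So $\THH(b_0)\to\THH(b_\infty)^{h\gamma}$ is an isomorphism modulo $p$, and the same follows for $\TC$.

It remains to compare with \eqref{MU-coassembly}.
The rings in
\[
	R(\gamma)\otimes\MU^{\otimes s}\too b_0,
	\qquad
	e\otimes\MU^{\otimes s}\too\tau_{\geq0}B\longleftarrow b_\infty
\]
are $\Tnp$-acyclic, and the three maps are $\rT(n)$-equivalences.
For the last map, this holds because the homotopy groups of $B$ modulo a type $n$ generalized Moore spectrum are discrete $p$-torsion $\ZZ_p$-representations.
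We conclude by purity.
\end{proof}

Next we turn to the Quillen--Lichtenbaum estimate, for which we need $\THH$ with coefficients.
For a connective ring spectrum $R$ and a bounded below bimodule $M$, write
\[
	T_r(R;M)=\THH(R;M^{\otimes_Rr}).
\]
This carries an action of $C_r$ and a $C_r$-equivariant Frobenius $\varphi\colon T_r(R;M)\to T_{pr}(R;M)^{tC_p}$, and the construction is lax symmetric monoidal in the pair $(R,M)$; see \cite{KMN}.
We use the following standard properties, which can be read off the cyclic bar construction.

\begin{enumerate}[label=(T\arabic*)]
\item\label{T-res} The restriction of $T_{rs}(R;M)$ to $C_r$ is $T_r(R;M^{\otimes_Rs})$, compatibly with $\varphi$.
\item\label{T-trace} For a map $R\to R'$ and an $R'$-bimodule $M$, we have $T_r(R;M)\simeq T_r(R';M\otimes_RR')$, compatibly with the action and with $\varphi$.
\item\label{T-exact} A cofiber sequence $M'\to M\to M''$ induces a finite equivariant filtration of $T_r(R;M)$. Its graded pieces are $T_r(R;M')$, $T_r(R;M'')$, and finite sums of spectra induced from proper subgroups.
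\end{enumerate}

For $\gamma\in\OD^\times$ and an $e$-module $N$, let $N_\gamma$ be the bimodule obtained by restriction along $(1,\gamma)\colon e\otimes e\to e$.
Note that $e_\gamma^{\otimes_er}\simeq e_{\gamma^r}$, and that $T_r(e;e_\gamma)$ is a commutative ring.
The next statement is our substitute for finite type.

\begin{prop}\label{complete}
Let $N$ be a perfect $e$-module, let $x_1,\dots,x_c\in(\mm,u)$ be homogeneous, and let $N^{(j)}=N/(x_1^j,\dots,x_c^j)$.
Then the homotopy groups of $T_r(e;N_\gamma)/p$ are finitely generated over $\pi_0e$, and
\[
	T_r(e;N_\gamma)/p\simeq\lim_jT_r(e;N^{(j)}_\gamma)/p.
\]
\end{prop}

\begin{proof}
The spectrum $T_r(e;N_\gamma)$ is the tensor product over $e$ of $\THH(e;e_{\gamma^r})$ with $r$ twists of $N$ by powers of $\gamma$.
The limit in the statement is its completion at the corresponding twists of the $x_i$.
So both claims follow once we know that $\THH(e;e_\gamma)/p$ has finitely generated homotopy groups for every $\gamma$.
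As $u$ has positive degree, it is enough to prove this for the connective commutative $A$-algebra $T=A\otimes_e\THH(e;e_\gamma)$.

The ring $\pi_0T$ is a quotient of $A$, and the cotangent complex $L_{T/A}$ is the base change of $\Sigma A\otimes_eL_e$.
The latter is almost perfect, because $L_{A/e}$ is almost perfect and so is $L_A$, the ring $A$ being noetherian with finite Frobenius \cite[\S3.3]{Ell}.
By \cite[Theorem 7.4.3.18 and Proposition 7.2.4.31]{HA}, the ring spectrum $T$ is noetherian.
Its homotopy groups are thus finitely generated over $A$.
\end{proof}

Let $\lambda$ be the standard character of $\TT$ and of its finite subgroups, and let $a\colon\Sph\to\Sph^\lambda$ be its Euler class.
For a ring $Y$ with an action of one of these groups, we say that $a^N=0$ in $Y$ if $\Sph\to\Sph^{N\lambda}\otimes Y$ is equivariantly null.
Recall that for $G=C_p$ and $G=\TT$ we have
\[
	Y^{tG}\simeq\colim_N(\Sph^{N\lambda}\otimes Y)^{hG}.
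\]

\begin{prop}\label{segal}
There are integers $d$ and $N$ such that the following hold for all $\gamma\in\OD^\times$.
\begin{enumerate}[label=(\arabic*)]
\item The fiber of $\varphi\colon T_1(e;e_\gamma)\otimes F\to T_p(e;e_\gamma)^{tC_p}\otimes F$ is $d$-truncated.
\item We have $a^N=0$ in $T_{p^2}(e;e_\gamma)^{tC_p}\otimes F$, for the residual action of $C_p$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $E\otimes F=0$, both $p$ and $u$ act nilpotently on the perfect $e$-module $e\otimes F$.
It therefore lies in the thick subcategory generated by $A$.

For (1), let $S(R;M)$ be the fiber of $\varphi\colon T_1(R;M)\to T_p(R;M)^{tC_p}$.
It is exact in $M$ by \ref{T-exact}, so it suffices to bound $S(e;A_\gamma)$ independently of $\gamma$.
The Frobenius of $\THH(k)$ inverts the B\"okstedt class \cite[Proposition 6.2]{BMS}, so $S(k;k)$ is bounded above.
By \ref{T-trace} we have $S(e;k)\simeq S(k;k\otimes_ek)$.
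The bimodule $k\otimes_ek$ is a finite extension of shifts of $k$, so $S(e;k)$ is $d'$-truncated for some $d'$.
Each bimodule $(A/(u_1^j,\dots,u_{n-1}^j))_\gamma$ is an iterated extension of copies of $k$, so the same bound holds for it.
Finally, $(-)^{tC_p}$ commutes with limits of uniformly bounded below towers, and Proposition \ref{complete} shows that $S(e;A_\gamma)$ is $d'$-truncated as well.

For (2), consider the following functor of a family of $R$-bimodules $M(\gamma)$ indexed by $\gamma\in\OD^\times$:
\[
	\Phi(R;M(\gamma))=\Big(\big(\prod_\gamma T_{p^2}(R;M(\gamma))\big)^{tC_p}\Big)^{tC_p}.
\]
Induction commutes with products, and the iterated Tate construction kills spectra induced from proper subgroups of $C_{p^2}$.
So $\Phi$ is exact by \ref{T-exact}.

The spectra $T_{p^2}(A;A_\gamma)$ are equivariant modules over $\THH(\Fp)$, and hence over $\ZZ$ with the trivial action \cite[\S IV.4]{NS}.
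Since $(\ZZ^{tC_p})^{tC_p}=0$ by \cite[Lemmas I.2.1 and I.2.2]{NS}, we get $\Phi(A;A_\gamma)=0$.
The bimodule $A\otimes_eA$ is a finite extension of shifts of $A$, so \ref{T-trace} gives $\Phi(e;A_\gamma)=0$.
Hence $\Phi(e;e_\gamma)\otimes F=0$.
This means that some power of $a$ vanishes in the ring $(\prod_\gamma T_{p^2}(e;e_\gamma))^{tC_p}\otimes F$, and we project to the factors.
\end{proof}

We need the second part for all cyclic $p$-groups, with a single exponent.
This can be arranged at the cost of tensoring with a finite complex of large type.

\begin{prop}\label{cyclic}
For every $N\geq1$ there are a nonzero $p$-local finite ring spectrum $P$ and an integer $N'$ with the following property.
If $l\geq1$ and $Y$ is a ring spectrum with an action of $C_{p^l}$, such that $a^N=0$ in its restriction to $C_p$, then $a^{N'}=0$ in $Y\otimes P$.
\end{prop}

\begin{proof}
By \cite{Mit}, there are nonzero finite complexes whose cohomology is free over any given finite sub-Hopf algebra of the Steenrod algebra.
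Let $P$ be the endomorphism ring of such a complex.
If the subalgebra is large enough, the vanishing theorem of \cite{AD,MW} gives constants $\epsilon<1/(4N)$ and $c$ with the following property.
For every $(-m)$-connective finite spectrum $X$, all elements of $\pi_0(P\otimes X)$ of Adams filtration greater than $\epsilon m+c$ vanish.
Choose $s\geq1$ with $s>4Ns\epsilon+c$.

Let $a'$ be the Euler class of the character $\lambda^p$ of $\TT$.
We claim that $(a')^s$ is divisible by $a^{2Ns+1}$ in $P$ with the trivial action.
The obstruction is its restriction to the unit sphere of $(2Ns{+}1)\lambda$, which is an element of $\pi_0(P\otimes X)$ for
\[
	X=\map\big(S((2Ns{+}1)\lambda)_+,\Sph^{s\lambda^p}\big)^{h\TT}.
\]
This is the dual of a Thom spectrum over $\mathbb{CP}^{2Ns}$, so it is finite and $(-4Ns)$-connective.
The mod $p$ Euler class of $\lambda^p$ is zero, so the obstruction is a product of $s$ classes of positive Adams filtration.
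It vanishes by the choice of $s$.

Now let $Y'$ be the coinduction of $Y$ to $\TT$.
As a $C_p$-spectrum it is the fiber of a self-map of $Y$, so $a^{2N}=0$ in its restriction to $C_p$.
The cofiber sequence $(\TT/C_p)_+\to\Sph\to\Sph^{\lambda^p}$ then gives $a^{2N}=a'y$ for some $y$ in the representation graded homotopy of $Y'$.
Raising to the $s$-th power and using the claim, we obtain a relation
\[
	a^{2Ns}(1-az)=0
\]
in $Y'\otimes P$, where $az$ has degree zero.
The underlying class of $1-az$ is $1$, so it is a unit, and $a^{2Ns}=0$.
We finish by applying the $C_{p^l}$-equivariant ring map $Y'\to Y$.
\end{proof}

For a positive power $\gamma$ of $g$ and $l\geq0$, define
\[
	\TR_l(\gamma)=\eq\Big(\varphi,\can\colon\prod_{i\geq0}T_{p^{l+i}}(e;e_\gamma)^{hC_{p^i}}\rightrightarrows\prod_{i\geq0}\big(T_{p^{l+i+1}}(e;e_\gamma)^{tC_p}\big)^{hC_{p^i}}\Big).
\]
This is a commutative ring with a residual action of $C_{p^l}$.
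By \ref{T-res}, its underlying ring is $\TR_0(\gamma^{p^l})$.
There are $C_{p^l}$-equivariant ring maps
\begin{equation}\label{maps}
	\TC(R(\gamma^{p^l}))\too\TR_l(\gamma)\too T_{p^l}(e;e_\gamma),
\end{equation}
where $C_{p^l}=\ZZ/p^l$ acts on the source through $\gamma$.
The second map is the projection to the factor $i=0$.

To construct the first map, recall that for a commutative ring $R$ with an automorphism $\gamma$, the ring $T_r(R;R_\gamma)$ is the colimit of
\[
	\RR/r\ZZ\too\RR/\ZZ=B\ZZ\xrightarrow{\ R\ }\mathrm{CAlg}(\Sp),
\]
with $C_r$ acting by deck transformations and $\varphi$ induced by the Tate diagonal at each point.
For $R=R(\gamma^{p^l})$ the action of $\ZZ$ factors through $C_{p^l}$.
So $T_{p^{l+i}}(R;R_\gamma)$ is $\THH(R)$, with its usual Frobenius and with the action restricted along $C_{p^{l+i}}\to\TT\times C_{p^l}$.
Restricting fixed points from $\TT$ to the subgroups $C_{p^i}$ therefore maps $\TC(R)$ equivariantly to the analogue of $\TR_l(\gamma)$ for $R$.
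We then apply the equivariant map $R\to e$.

\begin{prop}\label{QL}
For every $p$-local finite complex $V$ of type at least $n{+}2$, there is an integer $b$ such that $\TR_0(\gamma)\otimes V$ is $b$-truncated for all positive powers $\gamma$ of $g$.
\end{prop}

\begin{proof}
Take $N$ as in Proposition \ref{segal}, and $P$ and $N'$ as in Proposition \ref{cyclic}.
We first treat $V=F\otimes P$.
Abbreviate $T_r=T_r(e;e_\gamma)\otimes V$.
By Proposition \ref{segal} and \ref{T-res}, the fibers of the maps $\varphi\colon T_{p^i}\to T_{p^{i+1}}^{tC_p}$ are $d$-truncated, for some $d$ independent of $i$ and $\gamma$.
By the same references and Proposition \ref{cyclic}, for $i\geq1$ we have $a^{N'}=0$ in the $C_{p^i}$-ring $T_{p^{i+1}}^{tC_p}$.

Let $i\geq1$ and let $x\in\pi_j(T_{p^i}^{hC_{p^i}})$ with $j>d+2N'$.
The map
\[
	\varphi\colon\pi_j(\Sph^{N'\lambda}\otimes T_{p^i})^{hC_{p^i}}\too\pi_j(\Sph^{N'\lambda}\otimes T_{p^{i+1}}^{tC_p})^{hC_{p^i}}
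\]
is injective and kills $a^{N'}x$, so $a^{N'}x=0$.
Since $a$ induces an isomorphism on $C_p$-Tate constructions, it follows that $\can(x)=0$.
In degrees above $d+2N'+1$, the map $\varphi-\can$ defining $\TR_0(\gamma)\otimes V$ thus agrees with $\varphi$ on homotopy groups, and is an isomorphism there.
This gives a bound independent of $\gamma$.

Now let $\Pi=\prod_\gamma\TR_0(\gamma)$.
We have shown that $\Pi\otimes V$ is bounded above for one nonzero finite $V$.
By the thick subcategory theorem \cite{HS}, the same holds for all $V$ of sufficiently large type.
Suppose that it holds in type $m{+}1$, where $m\geq n{+}2$, and let $V$ be of type $m$ with a $v_m$-self map $w$.
Then $w$ acts invertibly on $\pi_*(\Pi\otimes V)$ in large degrees, so in these degrees $\Pi\otimes V$ agrees with $\Pi\otimes w^{-1}V$.
The latter vanishes by the redshift bound \eqref{bound}, because \eqref{maps} makes $\Pi$ an algebra over $\TC(R(g))$.
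The result follows by descending induction on the type.
\end{proof}

We now combine descent with this estimate.
Given a spectrum $X$ with an action and an equivariant map $\Sph\to X$, we say that $av^N$ \emph{vanishes in} $X$ if the resulting map $\Sph^{N|v|}\to\Sph^\lambda\otimes F\otimes X$ is equivariantly null.

\begin{prop}\label{euler}
Suppose that $L_{\Tnp}\KK(E^{hg})$ is $\Knp$-local.
Then there is an integer $N$ such that $av^N$ vanishes in the $C_{p^l}$-ring $T_{p^l}(e;e_\gamma)$ for all $l$ and all positive powers $\gamma$ of $g$.
\end{prop}

\begin{proof}
The $C_{p^l}$-equivariant ring map
\[
	\TC(R(\gamma^{p^l}))\too\TC(e)^{h\gamma^{p^l}}
\]
is a $\Knp$-equivalence by Proposition \ref{descent}.
Both sides are modules over $\TC(R(g))$, so by the assumption they satisfy \eqref{criterion}.
The map is therefore a $\Tnp$-equivalence.

The target is an equivariant algebra over the cochains on $B(p^l\ZZ)=\RR/p^l\ZZ$.
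As a $C_{p^l}$-space this is the unit circle $S(\lambda)$, on which $a$ restricts to zero.
Hence $a=0$ in $L_{\Tnp}\TC(R(\gamma^{p^l}))$, and by \eqref{maps} also in $L_{\Tnp}\TR_l(\gamma)$.

Let $b$ be the bound of Proposition \ref{QL} for $V=F/v$.
The fiber of
\[
	F\otimes\TR_l(\gamma)\too v^{-1}F\otimes\TR_l(\gamma)\simeq F\otimes L_{\Tnp}\TR_l(\gamma)
\]
is a filtered colimit of extensions of desuspensions of $F/v\otimes\TR_l(\gamma)$, so it is $b$-truncated.
After applying $(\Sph^\lambda\otimes-)^{hC_{p^l}}$, the map is thus injective on homotopy groups in degrees above $b+2$.
If $N|v|>b+2$, then $av^N$ vanishes in $\TR_l(\gamma)$, and by \eqref{maps} it vanishes in $T_{p^l}(e;e_\gamma)$.
\end{proof}

Because $N$ does not depend on $\gamma$, we can let $\gamma$ tend to the identity.

\begin{prop}\label{limit}
If an integer $N$ as in the conclusion of Proposition \ref{euler} exists, then $L_{\Tnp}\KK(E)=0$.
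\end{prop}

\begin{proof}
Let $M^{(j)}=e/(p^j,u_1^j,\dots,u_{n-1}^j,u^j)$, regarded as a symmetric bimodule.
We claim that for some positive power $\gamma$ of $g$ there is an isomorphism of bimodules $M^{(j)}_\gamma\simeq M^{(j)}$ preserving $1\in\pi_0M^{(j)}$.

Let $\mathcal{F}$ be the smallest stable subcategory of $e$-bimodules containing $k$.
It contains $M^{(j)}$.
The spectrum $k\otimes_{e\otimes e}k$ is a finite extension of shifts of $\THH(k)$, so its homotopy groups are finite dimensional.
Hence the groups of morphisms in $\mathcal{F}$ have finite length over $W(k)$, acting through the left copy of $e$.
Since $k$ is a union of finite fields, every automorphism of a $W(k)$-module of finite length has finite order.

The functor $-\otimes_ee_g$ is a $W(k)$-linear autoequivalence of $\mathcal{F}$ that fixes $k$.
If a power of it fixes two objects, then after choosing the isomorphisms it acts with finite order on the morphisms between them.
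A further power thus fixes any given morphism, and so fixes its cofiber.
It follows that a power fixes $M^{(j)}$.
The resulting automorphism of $\pi_0M^{(j)}$ has finite order too, which proves the claim.

Fix $r=p^l$.
An element of $\pi_0M$ induces an equivariant map $\Sph=T_r(\Sph;\Sph)\to T_r(e;M)$, naturally in the bimodule $M$.
Applying this to $e_\gamma\to M^{(j)}_\gamma\simeq M^{(j)}$, we find that $av^N$ vanishes in $T_r(e;M^{(j)})$ for all $j$.
Set
\[
	X=\Sph^\lambda\otimes F\otimes\THH(e),
	\qquad
	X^{(j)}=\Sph^\lambda\otimes F\otimes T_r(e;M^{(j)}).
\]
By Proposition \ref{complete}, we have $X\simeq\lim_jX^{(j)}$ as $C_r$-spectra, and the homotopy groups of $X^{(j)}$ have finite length over $W(k)$.
The tower is equivariantly linear over the spherical Witt vectors $\Sph_{W(k)}\simeq\THH(\Sph_{W(k)})^\wedge_p$, on which the action is trivial.
As $S(m\lambda)$ is a finite free $C_r$-complex, the groups
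\[
	\pi_*\map(S(m\lambda)_+,X^{(j)})^{hC_r}
\]
also have finite length, and so their $\lim^1$ over $j$ vanishes.
Therefore the class $av^N\in\pi_*X^{h\TT}$ maps to zero in $\map(S(m\lambda)_+,X)^{hC_{p^l}}$, for all $m$ and $l$.

Since $F$ is $p$-power torsion, we have
\[
	X^{h\TT}\simeq\lim_l\map(S(l\lambda)_+,X)^{hC_{p^l}},
\]
and this remains true with any multiple of $\lambda$ in the definition of $X$, compatibly with products.
Thus $av^N$ lies in the $\lim^1$ term of a tower of graded ring spectra, so its square is zero.
Inverting $a$, we see that $v$ is nilpotent in $F\otimes\THH(e)^{t\TT}$.
That is, $\THH(e)^{t\TT}$ is $\Tnp$-acyclic.
So is $\THH(e)_{h\TT}$, because $\THH(e)$ is a module over the $\Tnp$-acyclic ring $e$.
The same then holds for $\THH(e)^{h\TT}$ and for $\TC(e)$, and by purity for $\KK(E)$.
\end{proof}

It remains to deduce the two theorems of the introduction.

\begin{thm}[{Theorem \ref{intro-class}}]\label{main-class}
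Let $H\subseteq\OD^\times$ be a closed subgroup.
Then $L_{\Tnp}\KK(E^{hH})$ is $\Knp$-local if and only if $H$ is finite.
\end{thm}

\begin{proof}
Suppose that $H$ is infinite.
It meets the finite index subgroup $1+p^2\OD$ nontrivially, so we may take $g\in H$.
By \cite{Yuan} we have $L_{\Tnp}\KK(E)\neq0$, so Propositions \ref{euler} and \ref{limit} show that $\KK(E^{hg})$ does not satisfy \eqref{criterion}.
Since it is a module over $\KK(E^{hH})$, neither does the latter.

Suppose that $H$ is finite.
By \cite{AK}, the ring $\KK(\BPn)$ satisfies \eqref{criterion}.
By \cite[Proposition 8.3]{ABM}, there is an $\mathbb{E}_3$-map from $\BPn$ to a ring whose underlying $\mathbb{E}_1$-ring is $E$, so $\KK(E)$ satisfies \eqref{criterion} as well.
The descent principle of \cite{BM} says that if $H$ acts on a symmetric monoidal idempotent complete stable category $\mathcal{C}$, then $\KK(\mathcal{C})$ and $\KK(\mathcal{C}^{hH})$ are acyclic for the same spectra.
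Hence $\KK(\mathrm{Perf}(E)^{hH})$ satisfies \eqref{criterion}.
By Galois descent, $\mathrm{Perf}(E)^{hH}$ is the category of dualizable $\KK(n)$-local $E^{hH}$-modules.
Its K-theory is $\Tnp$-equivalent to $\KK(E^{hH})$ by \cite[Proposition 4.15]{CMNN}.
\end{proof}

\begin{thm}[{Theorem \ref{intro-cyc}}]\label{main-cyc}
For $h\geq3$, the cyclotomically complete spectrum $\Sph_{\rT(h)}[\omega_{p^\infty}]$ is not $\KK(h)$-local.
\end{thm}

\begin{proof}
This spectrum is cyclotomically complete because a ring is local with respect to itself.
Put $n=h-1$.
By \cite{CSY}, the $\KK(n)$-local cyclotomic extension of the sphere is classified by a continuous character of its Galois group with values in $\ZZ_p^\times$.
Let $H$ be the kernel of this character on $\OD^\times$, so that there is a ring map $\Sph_{\rT(n)}[\omega_{p^\infty}]\to E^{hH}$.
The $p$-adic Lie group $\OD^\times$ has dimension $n^2>1$, so $H$ is infinite.

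If $\Sph_{\Tnp}[\omega_{p^\infty}]$ satisfied \eqref{criterion}, then by Theorem \ref{cyc-redshift} so would $\KK(\Sph_{\rT(n)}[\omega_{p^\infty}])$, and hence so would its module $\KK(E^{hH})$.
This contradicts Theorem \ref{main-class}.
\end{proof}

\begin{thebibliography}{BMCSY25}

\bibitem[AD73]{AD} D.~W. Anderson and D.~M. Davis. A vanishing theorem in homological algebra. \emph{Comment. Math. Helv.} 48, 1973.

\bibitem[AK26]{AK} G. Angelini-Knoll. Syntomic cohomology of truncated Brown--Peterson spectra. arXiv:2602.14380.

\bibitem[ABM26]{ABM} C. Ausoni, H.~\"O. Bay{\i}nd{\i}r, and T. Moulinos. Adjunction of roots, algebraic K-theory and chromatic redshift. \emph{Compos. Math.}, 2026.

\bibitem[BCSY24]{BCSY} T. Barthel, S. Carmeli, T.~M. Schlank, and L. Yanovski. The chromatic Fourier transform. \emph{Forum Math. Pi} 12, 2024.

\bibitem[BM26]{BM} S. Ben-Moshe. The redshift bound from Quillen--Lichtenbaum. arXiv:2608.02180.

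\bibitem[BMCSY25]{BMCSY} S. Ben-Moshe, S.~Carmeli, T.~M. Schlank, and L. Yanovski. Descent and cyclotomic redshift for chromatically localized algebraic K-theory. \emph{J. Amer. Math. Soc.} 38, 2025.

\bibitem[BMS19]{BMS} B. Bhatt, M. Morrow, and P. Scholze. Topological Hochschild homology and integral $p$-adic Hodge theory. \emph{Publ. Math. IH\'ES} 129, 2019.

\bibitem[BHLS23]{BHLS} R. Burklund, J. Hahn, I. Levy, and T.~M. Schlank. K-theoretic counterexamples to Ravenel's telescope conjecture. arXiv:2310.17459.

\bibitem[CSY24]{CSY} S. Carmeli, T.~M. Schlank, and L. Yanovski. Chromatic cyclotomic extensions. \emph{Geom. Topol.} 28, 2024.

\bibitem[CMNN24]{CMNN} D. Clausen, A. Mathew, N. Naumann, and J. Noel. Descent and vanishing in chromatic algebraic K-theory via group actions. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 57, 2024.

\bibitem[DH04]{DH} E.~S. Devinatz and M.~J. Hopkins. Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups. \emph{Topology} 43, 2004.

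\bibitem[HW22]{HW} J. Hahn and D. Wilson. Redshift and multiplication for truncated Brown--Peterson spectra. \emph{Ann. of Math.} 196, 2022.

\bibitem[HS98]{HS} M.~J. Hopkins and J.~H. Smith. Nilpotence and stable homotopy theory II. \emph{Ann. of Math.} 148, 1998.

\bibitem[KMN23]{KMN} A. Krause, J. McCandless, and T. Nikolaus. Polygonic spectra and TR with coefficients. arXiv:2302.07686.

\bibitem[LMMT24]{LMMT} M. Land, A. Mathew, L. Meier, and G. Tamme. Purity in chromatically localized algebraic K-theory. \emph{J. Amer. Math. Soc.} 37, 2024.

\bibitem[Lur17]{HA} J. Lurie. \emph{Higher Algebra}. 2017.

\bibitem[Lur18]{Ell} J. Lurie. \emph{Elliptic Cohomology II: Orientations}. 2018.

\bibitem[Mat17]{Mat} A. Mathew. THH and base-change for Galois extensions of ring spectra. \emph{Algebr. Geom. Topol.} 17, 2017.

\bibitem[MW81]{MW} H. Miller and C. Wilkerson. Vanishing lines for modules over the Steenrod algebra. \emph{J. Pure Appl. Algebra} 22, 1981.

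\bibitem[Mit85]{Mit} S.~A. Mitchell. Finite complexes with $A(n)$-free cohomology. \emph{Topology} 24, 1985.

\bibitem[NS18]{NS} T. Nikolaus and P. Scholze. On topological cyclic homology. \emph{Acta Math.} 221, 2018.

\bibitem[Rav84]{Rav} D.~C. Ravenel. Localization with respect to certain periodic homology theories. \emph{Amer. J. Math.} 106, 1984.

\bibitem[Yua21]{Yuan} A. Yuan. Examples of chromatic redshift in algebraic K-theory. arXiv:2111.10837.

\end{thebibliography}

\end{document}
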